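\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\SL}{\mathrm{SL}_2(\bbC)}
\newcommand{\SU}{\mathrm{SU}_2}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\adj}{adj}
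\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\res}{res}

\title[Closed CMC surfaces in hyperbolic space]{Closed Constant Mean Curvature Surfaces in Hyperbolic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Loop group methods are used to show that hyperbolic $3$-space contains
closed immersed surfaces of every genus $g\ge2$ and every constant mean
curvature $H>1$, and that the same holds in the $3$-sphere for every $H>0$.
\end{abstract}

\maketitle

\section*{Introduction}

A \emph{closed CMC surface} in the three-dimensional space form of
curvature $\kappa$ is an immersion of a compact connected oriented
surface with constant mean curvature $H$. It is \emph{simple} if it does
not factor through a nontrivial covering. Comparison with an enclosing
sphere shows that $H^2+\kappa>0$ is necessary. The existence problem asks,
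for each genus, whether this is the only restriction.

In $\bbR^3$ the problem was solved by Wente~\cite{We} in genus one and by
Kapouleas~\cite{K1,K2} in higher genus. There scaling makes all values of
$H$ equivalent, while in a curved space form each $H$ is a separate
problem. In $\bbH^3$, tori are studied in~\cite{Bo,UY}; I know of no
earlier existence proof in any genus $g\ge2$. In $\bbS^3$,
Lawson~\cite{La} treated $H=0$, and the constructions of~\cite{BP,Bu,HHT}
give higher genus for restricted $H$ or $g$. The variational method
of~\cite{GL} bounds the genus from above but does not prescribe it.

Here the problem is solved for all $g\ge2$. For every $H>1$ in $\bbH^3$,
and every $H>0$ in $\bbS^3$, there are infinitely many noncongruent simple
closed CMC surfaces of genus $g$ and mean curvature $H$
(theorem~\ref{thm:main}). Thus in these genera $H^2+\kappa>0$ is the only
restriction in any space form.

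The key idea is taken from Schmitt's construction of trinoids~\cite{S}. A
second order equation on a sphere with three singular points has rigid
monodromy. If the exponent differences $\theta_j(\lambda)$ satisfy
\[
\theta_0+\theta_1+\theta_2>1,\qquad \theta_i+\theta_j<1+\theta_l
\]
for each value $\lambda\in\bbS^1$ of the loop parameter, then the monodromy
is unitarizable at each such $\lambda$, and the pointwise unitarizers
combine into one loop. The method of Dorfmeister, Pedit and
Wu~\cite{DPW} then gives a CMC surface with Delaunay ends.

We use this to make one half of a closed surface, cut off its ends far
out, and reflect in a plane. The obstacle in $\bbH^3$ is that geodesics
diverge: all ends can meet one distant plane orthogonally only if they run
towards the same ideal point. We arrange this with $g$ unduloid ends and
one nodoid end whose weights cancel. The monodromy is then reducible to
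first order at the point where the Sym formula is evaluated, and a
B\"acklund transformation there selects which way the ends run. Rigidity
is used a second time to show that the half surface is nondegenerate. This
allows the error made in cutting to be removed.

\textbf{Related ideas.}
Trinoids in $\bbS^3$ and $\bbH^3$ were constructed in~\cite{SKKR}, and a
Euclidean trinoid with three parallel ends is pictured in~\cite{S}.
Lemma~\ref{lem:asym} adapts the asymptotics argument of~\cite{S,KRS}.
Simple factors are due to Terng and Uhlenbeck~\cite{TU} and were applied
to $n$-noids in~\cite{KSS}. Joining Delaunay ends to each other is the
method of~\cite{Ra,JP}. Nondegeneracy of embedded-end trinoids in $\bbR^3$
was proved in~\cite{KKR} by a different argument.

\subsection*{Outline of the paper}
\mbox{}

Section~\ref{sec:prelim} (Preliminary) fixes the frames and the loop group
operations.

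Section~\ref{sec:del} (Delaunay ends) describes the model surfaces and
convergence to them.

Section~\ref{sec:half} (Unitarization and half surfaces) builds the half
surfaces (theorem~\ref{thm:half}).

Section~\ref{sec:jac} (Jacobi fields) proves their nondegeneracy
(theorem~\ref{thm:nondeg}).

Section~\ref{sec:closed} (Constructing closed surfaces) carries out the
doubling and proves theorem~\ref{thm:main}.

\section{Preliminary}\label{sec:prelim}

\subsection{Frames}

\begin{notation}
Fix $\kappa=\pm1$ and $H>0$ with $H^2+\kappa>0$. Let $(\sn,\cs)$ be
$(\sinh,\cosh)$ if $\kappa=-1$ and $(\sin,\cos)$ if $\kappa=1$. Write
$H=\cs\ell/\sn\ell$ with $\ell>0$, and $\ell<\pi/2$ if $\kappa=1$. Put
\[
\zeta(\lambda)=\lambda+\lambda^{-1}-2\cs\ell .
\]
The \emph{Sym points} are the following zeros of $\zeta$:
$\lambda_0=e^{-\ell}$ if $\kappa=-1$, and $e^{\pm i\ell}$ if $\kappa=1$.

We identify $\bbS^3$ with $\SU$, and $\bbH^3$ with the positive hermitian
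matrices of determinant one. Ideal points of $\bbH^3$ are lines in
$\bbC^2$. The conjugate transpose of $X$ is $X^\dagger$, its operator norm
is $|X|$, the $E_{ij}$ are the matrix units, and $\sigma=\diag(1,-1)$. A
matrix function of $\lambda$ is \emph{normalized} if its value at $0$ is
upper triangular with positive diagonal. A \emph{positive loop} is a
normalized $\SL$-valued function holomorphic on the closed unit disk.
Complex coordinates are written $w=s+it$.
\end{notation}

A \emph{frame} is a map $F(w,\lambda)\in\SL$, holomorphic in
$\lambda\in\bbC^*$ and unitary on $\bbS^1$, for which
\begin{equation}\label{eq:alpha}
\alpha=F^{-1}dF=
\begin{pmatrix}c&\lambda^{-1}a\\ b&-c\end{pmatrix}dw-
\begin{pmatrix}\bar c&\bar b\\ \lambda a&-\bar c\end{pmatrix}d\bar w
\end{equation}
with $a>0$ and $c=\frac12(\log a)_w$. Flatness of $\alpha$ says that
$Q=ab$ is holomorphic and
\begin{equation}\label{eq:gauss}
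(\log a)_{w\bar w}+a^2-|b|^2=0 .
\end{equation}
The Sym formulas are
\begin{align*}
f&=F(\lambda_0)F(\lambda_0)^\dagger,&
\nn&=F(\lambda_0)\sigma F(\lambda_0)^\dagger&&(\kappa=-1),\\
f&=F(e^{i\ell})F(e^{-i\ell})^{-1},&
\nn&=-iF(e^{i\ell})\sigma F(e^{-i\ell})^{-1}&&(\kappa=1).
\end{align*}
Differentiating them shows that $f$ is a conformal immersion with unit
normal $\nn$, mean curvature $H$, and
\begin{equation}\label{eq:forms}
|df|^2=4a^2\sn^2\!\ell\,|dw|^2,\qquad
\langle f_{ww},\nn\rangle=-2Q\sn\ell .
\end{equation}
The orientation of $(f_s,f_t,\nn)$ is the same for all frames. The Jacobi
equation of $f$ is
\begin{equation}\label{eq:jacobi}
u_{w\bar w}+2(a^2+|b|^2)u=0 .
\end{equation}
By~\eqref{eq:alpha}, $\Psi=F\sigma F^{-1}$ solves~\eqref{eq:jacobi} for
every $\lambda$.

\subsection{Potentials}

Let $p(w,\lambda)$ be holomorphic for $\lambda\ne0$, with a simple pole of
residue $Q(w)$ at $\lambda=0$. The equation $y''=py$ is equivalent to
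\begin{equation}\label{eq:xi}
d\Phi=\Phi\xi,\qquad
\xi=\begin{pmatrix}0&\lambda^{-1}\\ \lambda p&0\end{pmatrix}dw .
\end{equation}

\begin{lemma}\label{lem:gauge}
Let $\alpha$ be of the form~\eqref{eq:alpha}, or let $\alpha=\xi$ and
$a=1$. Let $G(w,\lambda)$ be holomorphic in $\lambda$ near $0$ and
normalized, with $\det G$ independent of $w$. Suppose that
$\tilde\alpha=G\alpha G^{-1}-dG\,G^{-1}$ extends holomorphically to
$0<|\lambda|\le1$ and is skew-hermitian on $\bbS^1$. Then $\tilde\alpha$
has the form~\eqref{eq:alpha}, with the same $Q$ and with
$\tilde a=aG_{11}(0)/G_{22}(0)$.
\end{lemma}

\begin{proof}
At $\lambda=0$ the $dw$ part has a simple pole with residue
$\tilde aE_{12}$. The $d\bar w$ part is regular there and upper triangular,
with diagonal $-\frac12(\log\tilde a)_{\bar w}\sigma$. Reflection in
$\bbS^1$ gives~\eqref{eq:alpha}. Finally $-Q$ is the residue of the
determinant of the $dw$ part. It is unchanged, because
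$\tr(E_{12}X)=0$ for upper triangular $X$.
\end{proof}

The Iwasawa theorem~\cite{PS} states that a real analytic loop
$\bbS^1\to\SL$ is uniquely a product $FB$ of a unitary loop and a positive
loop, and that the factors depend smoothly on parameters. If $\Phi=FB$
solves~\eqref{eq:xi}, then lemma~\ref{lem:gauge} applies with $G=B$. If
moreover $\Phi$ is holomorphic for $0<|\lambda|\le1$, then $F$ is a
frame. This is the construction of~\cite{DPW}.

Under a M\"obius change of coordinate $\tilde w=\gamma(w)$, let $p\,dw^2$
transform as a quadratic differential and $y$ as a $(-\frac12)$-form. Then
$\Phi$ is multiplied on the right by
\[
S_\gamma=\begin{pmatrix}\gamma'^{-1/2}&0\\
\frac12\lambda\gamma''\gamma'^{-3/2}&\gamma'^{1/2}\end{pmatrix},
\]
which is defined up to sign. So $F$ is multiplied on the right by a
diagonal unitary matrix $h_\gamma$ independent of $\lambda$, and $f$ and
$\Psi$ do not change.

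\subsection{Simple factors}

Let $\kappa=-1$ and $\beta=(\lambda_0-\lambda)/(1-\lambda_0\lambda)$. For a
line $L\subset\bbC^2$ with orthogonal projection $\pi_L$, let $D_L$ be
$\beta\pi_L+(I-\pi_L)$ multiplied on the left by the element of $\SU$ which
makes it normalized. It is unitary on $\bbS^1$, has determinant $\beta$,
and depends smoothly on $L$. For diagonal $h\in\SU$ we have
$D_{h^{-1}L}=h^{-1}D_Lh$.

\begin{lemma}\label{lem:simple}
If $F$ is a frame and $l(w)=F(w,\lambda_0)^{-1}L$, then
$\tilde F=D_LFD_l^{-1}$ is a frame with the same $Q$.
\end{lemma}

\begin{proof}
The only term that can have a pole in $0<|\lambda|\le1$ is
$\beta^{-1}(I-\pi_L)F\pi_l$, and $(I-\pi_L)F\pi_l$ vanishes at
$\lambda_0$. Now apply lemma~\ref{lem:gauge} with $G=D_l$.
\end{proof}

\section{Delaunay ends}\label{sec:del}

\subsection{Delaunay frames}

\begin{definition}
Let $n$ be a positive integer and $\tau\ne0$ a small real number. Put
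$\theta=\sqrt{1+\tau\zeta}/n$, and assume that $0<\theta<1$ on $\bbS^1$.
Let $\theta_*<1$ be the maximum of $\theta$ on $\bbS^1$. A flat connection
$\alpha^0$ of the form~\eqref{eq:alpha} is a \emph{Delaunay connection of
type $(\tau,n)$} if it is independent of $t$, has $Q=\tau/4n^2$, and
\[
\calA=-i\alpha^0(\partial_t)=
\begin{pmatrix}d&\lambda^{-1}a+b\\ b+\lambda a&-d\end{pmatrix},
\qquad d=\frac{a'}{2a},
\]
has eigenvalues $\pm\theta/2$.
\end{definition}

For such a connection, \eqref{eq:gauss} and the determinant of $\calA$
give
\begin{equation}\label{eq:ode}
\begin{gathered}
d'=2(b^2-a^2),\qquad d^2+(a+|b|)^2=\theta_*^2/4,\\
d^2+(a-|b|)^2=\min_{\bbS^1}\theta^2/4>0 .
\end{gathered}
\end{equation}
Hence $a$ is periodic and not constant, and the zeros of $d$ are simple and
equally spaced. We call them \emph{turning points}; $a$ is even about each.
If $F^0$ is a frame for $\alpha^0$, then $\Lambda^0=F^0\calA(F^0)^{-1}$ is
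constant and $F^0(w+it)=\exp(it\Lambda^0)F^0(w)$.

The next lemma records what is needed about the corresponding surface
$f^0$; compare~\cite{KKMS}.

\begin{lemma}\label{lem:del}
(i) $f^0$ is a surface of revolution with rotation angle $t/n$. It is
symmetric in the planes orthogonal to the axis through the circles given by
the turning points. The normal component of translation along the axis is
$\pm2nd$.

(ii) Consecutive planes are a distance $T(\tau)$ apart. The function $T$ is
continuous, and as $\tau\to0$,
\[
T(\tau)\to T_0>0,\qquad (T(\tau)-T_0)/\tau\to+\infty .
\]

(iii) If $\kappa=-1$, there is a sign $\epsilon_*$, independent of $\tau$
and $n$, with the following property. As $s\to-\infty$, $f^0$ tends to the
eigenline of $\Lambda^0(\lambda_0)$ whose eigenvalue has sign $\epsilon_*$.
\end{lemma}

\begin{proof}
At the Sym points $\Lambda^0$ has eigenvalues $\pm1/2n$, so translation in
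$t$ acts by rotation about a geodesic. Let $r$ be the distance to this axis,
$x$ the coordinate along it, and $\rho=\sn^2r$. By~\eqref{eq:forms},
$\sqrt\rho=2na\sn\ell$, and the principal curvatures of the parallels and
meridians are $H\pm m/\rho$ with $m=\tau\sn\ell$.

Orient $x$ so that, for some angle $\psi$, the unit vector along $-f^0_s$
and the normal are
\[
\sin\psi\,\partial_r+\frac{\cos\psi}{\cs r}\,\partial_x,\qquad
\nn=-\cos\psi\,\partial_r+\frac{\sin\psi}{\cs r}\,\partial_x .
\]
The normal component of $\partial_x$ is $\cs r\sin\psi$. This is the
derivative of $\sqrt\rho$ by arclength, namely $-2nd$. The symmetry follows
from the evenness of $a$. This proves (i).

The curvature of the parallels gives $\sn r\cs r\cos\psi=m+H\rho$. So
$\rho$ oscillates between the roots $\rho_1<\rho_2$ of
$\rho(1-\kappa\rho)-(m+H\rho)^2$. They satisfy $\sqrt{\rho_1}=O(m)$ and
$\rho_2=(H^2+\kappa)^{-1}+O(m)$. Between turning points, $x$ advances by
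\[
T=\frac1{\sqrt{H^2+\kappa}}\int_0^{\pi/2}
\frac{m+H\rho}{(1-\kappa\rho)\sqrt\rho}\,d\phi,\qquad
\rho=\rho_1\cos^2\phi+\rho_2\sin^2\phi .
\]
The part containing $H\rho$ equals $T_0+O(m)$ with $T_0>0$, because
$\sqrt\rho$ is Lipschitz in $(\sqrt{\rho_1},\sqrt{\rho_2})$. The coefficient
of $m$ in the other part tends to $+\infty$ by Fatou's lemma. This proves
(ii).

Since $T>0$, we have $x\to+\infty$ as $s\to-\infty$. The orientation of
$(f_s^0,f_t^0,\nn)$ is fixed, so the direction of $x$ is related to the
sense of rotation by a rule which does not depend on $\tau$ or $n$. This is
(iii).
\end{proof}

\begin{lemma}\label{lem:modes}
Let $V=8(a^2+b^2)$ and let $\varepsilon>0$ be small.

(i) If $v_{ss}+v_{tt}+Vv=0$ on $\bbR\times\bbR/2\pi\bbZ$ and
$v=O(e^{\varepsilon|s|})$, then $v$ is independent of $t$.

(ii) Solutions of $v''+Vv=0$ grow at most linearly, $d$ is one of them, and
no nonzero solution tends to $0$ as $s\to+\infty$.
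\end{lemma}

\begin{proof}
By~\eqref{eq:ode}, $\varphi=a+|b|$ satisfies
$\varphi''+V\varphi=\theta_*^2\varphi$. As $\theta_*<1$, for small
$\varepsilon$ the function $\chi=\varphi\cosh(2\varepsilon s)$ satisfies
$\chi''+(V-1)\chi<0$. A real Fourier coefficient $v_j$ of $v$ with $j\ge1$
solves $v_j''+(V-j^2)v_j=0$. The quotient $v_j/\chi$ tends to $0$ at
$\pm\infty$, and it has no positive maximum or negative minimum. So
$v_j=0$.

Differentiating the first equation in~\eqref{eq:ode} gives $d''+Vd=0$.
Since $d$ is periodic, the period map of this equation is unipotent. This
gives (ii).
\end{proof}

\subsection{Convergence to Delaunay surfaces}

\begin{notation}
The symbol $O(e^{\delta s})$ refers to $s\to-\infty$ and includes all
derivatives in $w$ and $\bar w$. The exponent $\delta>0$ may decrease from
line to line. All estimates below are uniform for $\tau$ in a compact
interval not containing $0$.

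A frame has a \emph{Delaunay end} if its connection is $2\pi i$-periodic on
a left half plane and equals $\alpha^0+O(e^{\delta s})$ for a Delaunay
connection $\alpha^0$.
\end{notation}

\begin{lemma}\label{lem:asym}
Let $p=\theta^2/4+O(e^w)$ be holomorphic in $e^w$. Let $\Phi=FB$
solve~\eqref{eq:xi}, with $\Phi(w+2\pi i)=U\Phi(w)$ and $U$ unitary on
$\bbS^1$. Then $U$ has eigenvalues $e^{\pm\pi i\theta}$, and $F$ has a
Delaunay end of type $(\tau,n)$. On $\bbS^1$,
\begin{equation}\label{eq:B}
|B|^2=O(e^{\theta_*|s|}).
\end{equation}
\end{lemma}

\begin{proof}
Write $\xi=(A+O(e^w))dw$. The eigenvalues of $A$ differ by
$\theta\notin\bbZ$. So for $\lambda$ near $\bbS^1$ the Frobenius method
gives $\Phi=Ke^{wA}P$, where $K$ is a loop independent of $w$ and
$P=I+O(e^w)$ is periodic. Thus $U=Ke^{2\pi iA}K^{-1}$. Since $|B|=|\Phi|$,
\eqref{eq:B} follows.

The eigenvalues of $U$ are distinct, so $KAK^{-1}$ is hermitian on
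$\bbS^1$. Factor $Ke^{wA}=F^0B^0$. Translation in $t$ multiplies this by a
unitary loop on the left. Hence $(F^0)^{-1}dF^0$ is a Delaunay connection
of type $(\tau,n)$, and $B^0$ satisfies~\eqref{eq:B}.

Now $\Phi=F^0EB^0$, where $E=B^0P(B^0)^{-1}$ satisfies
$|E-I|=O(e^{(1-\theta_*)s})$ on $\bbS^1$. The positive factor $E_+$ of $E$
gives $B=E_+B^0$. We have $|E_+^{\pm1}|=|E^{\pm1}|$ on $\bbS^1$, so by the
maximum principle the diagonal entries of $E_+(0)$ are within
$O(e^{(1-\theta_*)s})$ of $1$. Thus $\log(a/a^0)$ decays exponentially.
Interior estimates for~\eqref{eq:gauss} give the same for its derivatives.
\end{proof}

\begin{lemma}\label{lem:end}
Let $F$ have a Delaunay end of type $(\tau,n)$, with
$F(w+2\pi i)=UF(w)$, where $U$ has eigenvalues $e^{\pm\pi i\theta}$. If
$n=1$, assume that $\kappa=-1$ and $U(\lambda_0)=-I$. Put
\[
\Lambda=\frac{\theta\,(U-U^{-1})}{4i\sin\pi\theta},
\qquad\text{so that}\quad U=e^{2\pi i\Lambda}.
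\]

(i) Near $\bbS^1$ and near the Sym points, $\Lambda$ is holomorphic and
$F^{-1}\Lambda F=\calA+O(e^{\delta s})$.

(ii) $f$ has period $2\pi in$ and is within $O(e^{\delta s})$ of a Delaunay
surface $f^0$ with connection $\alpha^0$.

(iii) If $\kappa=1$, the axis of $f^0$ is the geodesic fixed by $U$. If
$\kappa=-1$, the end tends to the eigenline of $\Lambda(\lambda_0)$ with
sign $\epsilon_*$, and any geodesic ending there can serve as the axis.
\end{lemma}

\begin{proof}
(i) The denominator can vanish at the points in question only if $n=1$ and
$\lambda=\lambda_0$. That zero is simple, and the numerator vanishes there.
The matrix $F^{-1}UF$ is the holonomy of $\alpha$ along a circle, so it is
$e^{2\pi i\calA}+O(e^{\delta s})$ locally uniformly in $\lambda$. This gives
the estimate where $\sin\pi\theta\ne0$. The maximum principle in $\lambda$
gives it at $\lambda_0$.

(ii) Fix $\lambda$ at a Sym point. If $\kappa=1$, then $F(F^0)^{-1}$
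converges exponentially along $t=0$. If $\kappa=-1$, then along $t=0$ the
frame $F^0$ is $e^{s\Omega}$ times a periodic matrix. Here $\Omega$
commutes with $\Lambda^0$, and its eigenvalues have nonzero real part
because $T>0$. Levinson's theorem~\cite[ch.~3]{CL} applies: an
exponentially small perturbation of a constant diagonal system has a
fundamental matrix equal to the unperturbed one times
$I+O(e^{\delta s})$.

In both cases, after multiplying $F^0$ on the left by a constant, we have
$F=F^0G$ with $G=I+O(e^{\delta s})$ along $t=0$. Integration in $t$ extends
this to $|t|\le2\pi n$. Both $F$ and $F^0$ change sign under
$w\mapsto w+2\pi in$, so $G$ is periodic.

(iii) By (i), $\Ad(F^0)^{-1}(\Lambda-\Lambda^0)\to0$ at the Sym points. If
$\kappa=1$ this gives $\Lambda=\Lambda^0$ there. If $\kappa=-1$, choose a
basis in which $\Omega$ is diagonal and $f^0$ tends to the first coordinate
line. The matrices which $\Ad(F^0)^{-1}$ contracts to $0$ are the multiples
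of $E_{12}$. So $\Lambda$ and $\Lambda^0$ agree on the first line, and
lemma~\ref{lem:del}(iii) applies. For the same reason, replacing $F^0$ by
$(I+zE_{12})F^0$ changes $G$ by $O(e^{\delta s})$. This moves the other
endpoint of the axis to any desired position.
\end{proof}

\section{Unitarization and half surfaces}\label{sec:half}

\subsection{The potentials}

\begin{definition}
Take a triangle in the hyperbolic plane $\calD$, with vertices $0,1,2$ and
the following data, where $\tau>0$ is small.
\[
\begin{array}{c|c|c|c|c}
\kappa&k&\text{angles}&(\tau_1,n_1)&(\tau_2,n_2)\\ \hline
-1&k\ge2&(\pi/k,\,0,\,0)&(-k\tau,\,k)&(\tau,\,1)\\
+1&k\ge3&(\pi/k,\,0,\,\pi/2)&(\tau,\,2)&\text{none}
\end{array}
\]
Let $\hat\Gamma$ be the group generated by reflections in the sides. Its
orientation preserving subgroup $\Gamma$ has the usual generators
$\gamma_j$ fixing the vertices, with $\gamma_0\gamma_1\gamma_2=1$. At a
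cusp $j$ we use a M\"obius coordinate $w$ in which $\calD$ is a left half
plane and $\gamma_j(w)=w+2\pi i$.

Put $\theta_j=\sqrt{1+\tau_j\zeta}/n_j$ at a cusp. At a vertex of positive
angle let $\pi\theta_j$ be that angle. Let $p\,dw^2$ be the
$\Gamma$-invariant holomorphic quadratic differential with
$p=\theta_j^2/4+O(e^w)$ at each cusp.
\end{definition}

The quotient $\calD/\Gamma$ is a sphere with three marked points. On it,
$p\,dw^2$ has at most simple poles at the vertices of positive angle and
prescribed quadratic residues at the cusps. So it exists and is unique. The
equation $y''=py$ descends to the hypergeometric equation with exponent
differences $\theta_0,\theta_1,\theta_2$.

Choose a global M\"obius coordinate in which the side joining vertices $0$
and $2$ is real. Let $\Phi$ solve~\eqref{eq:xi}, with $\Phi=I$ at a point of
this side. Then $\Phi$ is holomorphic in $\lambda\in\bbC^*$, and
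\[
\gamma^*\Phi=M_\gamma\Phi S_\gamma\quad(\gamma\in\Gamma),\qquad
\Phi(\bar w,\bar\lambda)=\overline{\Phi(w,\lambda)} .
\]
The matrices $M_\gamma$ form a representation up to sign. The generators
can be given signs so that their product is $I$ and their eigenvalues are
$-e^{\pm\pi i\theta_j}$.

\subsection{Unitarization}

We use the following criterion~\cite[\S5.4]{S}, \cite{SKKR}. Let three
elements of $\SL$ have product $I$ and eigenvalues $e^{\pm2\pi i\nu_j}$
with $0<\nu_j<\frac12$. If $\sum\nu_j<1$ and each $\nu_j$ is less than the
sum of the other two, then they generate an irreducible group conjugate
into $\SU$.

\begin{lemma}\label{lem:unit}
There is a unique positive loop $C$ such that all
$U_\gamma=CM_\gamma C^{-1}$ are unitary on $\bbS^1$. It depends continuously
on $\tau$, and $C(\bar\lambda)=\overline{C(\lambda)}$. On $\bbS^1$ the
representation $U$ is irreducible.
\end{lemma}

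\begin{proof}
With $\nu_j=(1-\theta_j)/2$, the criterion asks for
\[
0<\theta_j<1,\qquad \theta_0+\theta_1+\theta_2>1,\qquad
\theta_i+\theta_j<1+\theta_l .
\]
If $\kappa=1$, these hold at $\tau=0$, and so for small $\tau$. If
$\kappa=-1$, then $x=-\tau\zeta$ is positive on $\bbS^1$, and
\begin{equation}\label{eq:theta}
\theta_0=1/k,\qquad \theta_1=\sqrt{1+kx}/k,\qquad \theta_2=\sqrt{1-x}.
\end{equation}
Concavity of the square root gives $\theta_1+\theta_2<1+\theta_0$. Also
$\theta_2<1$ and $\theta_0<\theta_1$, so $\theta_0+\theta_2<1+\theta_1$. The
remaining inequalities hold at $\tau=0$.

So at each $\lambda\in\bbS^1$ there is a unique invariant positive
hermitian form of determinant one. It spans the kernel of a linear system
of constant rank, and hence is real analytic in $(\lambda,\tau)$. Let $C$ be
the positive Iwasawa factor of its square root. This is the nonsingular
case of the gluing theorem of~\cite{S}. Any positive loop with the required
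property has the same $C^\dagger C$, and so equals $C$. Reflection in the
real axis normalizes $\Gamma$, so the reality of $C$ follows from
uniqueness.
\end{proof}

\subsection{The monodromy at the Sym point}

Let $\kappa=-1$. Write $U_j=U_{\gamma_j}$, with the signs at the cusps as
in lemma~\ref{lem:asym}, and let $\Lambda_j$ be as in lemma~\ref{lem:end}.

\begin{lemma}\label{lem:sym}
(i) $U_2(\lambda_0)=-I$. Near $\lambda_0$ there is a holomorphic basis in
which $U_0$ is diagonal, $(U_2)_{12}$ has a simple zero and $(U_2)_{21}$ has
a double zero.

(ii) The first basis vector at $\lambda_0$ spans the only common eigenline
$L$ of $U_0(\lambda_0)$ and $\Lambda_2(\lambda_0)$. It is also an eigenline
of $\Lambda_1(\lambda_0)$. The eigenvalues of $\Lambda_1(\lambda_0)$ and
$\Lambda_2(\lambda_0)$ on $L$ have the same sign.

(iii) The matrices $D_LU_\gamma D_L^{-1}$ are holomorphic at $\lambda_0$ and
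satisfy (i) and (ii), with the opposite sign.
\end{lemma}

\begin{proof}
(i) At $\lambda_0$ the exponent differences are $(1/k,1/k,1)$. The
hypergeometric equation is determined by them, so it is an Euler equation
which is regular at vertex $2$. Hence $U_2(\lambda_0)=-I$.

The eigenvalues of $U_0$ are constant and distinct. In an eigenbasis,
$(U_2)_{12}(U_2)_{21}$ is a nonzero constant multiple of
\[
\tr(U_0U_2U_0^{-1}U_2^{-1})-2
=16\prod_{\pm,\pm}\cos\frac\pi2(\theta_0\pm\theta_1\pm\theta_2).
\]
This is the Fricke trace identity. By~\eqref{eq:theta},
\[
\theta_0-\theta_1+\theta_2=1-x+O(x^2),\qquad
-\theta_0+\theta_1+\theta_2=1-\tfrac{k+1}8x^2+O(x^3),
\]
and $x$ has a simple zero at $\lambda_0$. The other two factors do not
vanish there. So the product has a zero of order three. Both entries
vanish, so their orders are one and two. Order the basis accordingly.

(ii) By (i), $\Lambda_2(\lambda_0)$ is upper triangular and not diagonal.
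Since $U_1=\pm U_0^{-1}U_2^{-1}$, the matrix $\Lambda_1(\lambda_0)$ is
diagonal. Let $\epsilon_j$ be the sign of the eigenvalue of
$\Lambda_j(\lambda_0)$ on $L$. From
$U_j=\cos\pi\theta_j+2i\theta_j^{-1}\sin(\pi\theta_j)\Lambda_j$ we get,
modulo $(\lambda-\lambda_0)^2$,
\[
(U_1)_{11}\equiv e^{\pi i\epsilon_1\theta_1},\qquad
(U_2^{-1})_{11}\equiv e^{-\pi i\epsilon_2\theta_2}.
\]
These two entries have constant ratio. So
$\epsilon_1\theta_1'+\epsilon_2\theta_2'=0$ at $\lambda_0$.
By~\eqref{eq:theta}, $\theta_1'=-\theta_2'\ne0$ there, and therefore
$\epsilon_1=\epsilon_2$.

(iii) Let $E$ be the matrix of the basis in (i). Since $D_L(\lambda_0)$
annihilates $L$, the matrix $D_LE\diag(\beta^{-1},1)$ is holomorphic and
invertible at $\lambda_0$. In this new basis the diagonal entries of the
monodromy are unchanged. The upper right entries are multiplied by $\beta$
and the lower left entries are divided by $\beta$. The two basis vectors
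thus exchange roles.
\end{proof}

\subsection{The half surfaces}

Let $C\Phi=FB$. By lemma~\ref{lem:asym}, $F$ has a Delaunay end of type
$(\tau_j,n_j)$ at each cusp. If $\kappa=1$, or if the sign in
lemma~\ref{lem:sym}(ii) is $\epsilon_*$, we keep these objects. Otherwise we
replace $F$, $B$, $C$, $U_\gamma$ by
\[
D_LFD_l^{-1},\qquad D_lB,\qquad D_LC,\qquad D_LU_\gamma D_L^{-1},
\]
with $l$ as in lemma~\ref{lem:simple}. The sign is continuous in $\tau$, so
the same choice is made for all small $\tau>0$. From now on the letters
refer to the objects so chosen.

\begin{theorem}\label{thm:half}
(i) $FB=C\Phi$, where $B$ is normalized and holomorphic on the closed disk,
and $\det B$ is $1$ or $\beta$. Moreover
$\gamma^*F=U_\gamma Fh_\gamma$. At each cusp $F$ has a Delaunay end of type
$(\tau_j,n_j)$, and~\eqref{eq:B} holds.

(ii) $f$ descends to a sphere $\Sigma$ with $k+1$ punctures if $\kappa=-1$,
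and with $k$ punctures if $\kappa=1$. It is equivariant under a finite
quotient $\calG$ of $\hat\Gamma$, whose generators act by reflections in
planes. Each end is the normal graph of a function $O(e^{\delta s})$ over
a Delaunay surface, and this function is invariant under the stabilizer of
the end.

(iii) If $\kappa=-1$, all these Delaunay surfaces have the axis of the
rotation $\gamma_0$ as their axis, and all ends run to the same endpoint of
it. If $\kappa=1$, all the axes pass through a point $o$ fixed by $\calG$.
\end{theorem}

\begin{proof}
(i) Only the case where a simple factor was applied needs proof. The line
$L$ is invariant under all $U_\gamma(\lambda_0)$. So
$\gamma^*l=h_\gamma^{-1}l$, which gives the equivariance. As $D_l$ is
unitary on $\bbS^1$, \eqref{eq:B} persists.

At a cusp, let $F$ and $\Lambda_j$ refer for the moment to the frame before
the change. Then $l$ is an eigenline of $F^{-1}\Lambda_jF$ at $\lambda_0$.
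By lemma~\ref{lem:end}(i) it is within $O(e^{\delta s})$ of an eigenline
$l^0(s)$ of $\calA(s,\lambda_0)$, and $F^0(\lambda_0)l^0$ is constant. So
the new connection is within $O(e^{\delta s})$ of the gauge transform of
$\alpha^0$ by $D_{l^0}$. That transform has the form~\eqref{eq:alpha} by
lemma~\ref{lem:simple}. It is independent of $t$, and its matrix $\calA$ is
conjugate to the old one. So it is a Delaunay connection of the same type.

(ii) Reflection in the real axis inverts $\gamma_0$ and $\gamma_2$. Hence
$\bar L=L$ in lemma~\ref{lem:sym}, and in all cases
$F(\bar w,\bar\lambda)=\overline{F(w,\lambda)}$. By the Sym formulas,
$f(\bar w)$ and $\nn(\bar w)$ are the transposes of $f(w)$ and $\nn(w)$.
Thus $f$ and $\nn$ are equivariant under $\hat\Gamma$. Each generating
reflection acts by an orientation reversing isometry which fixes a curve,
that is, by reflection in a plane.

At each cusp $\gamma_j^{n_j}$ acts trivially. So the action of $\Gamma$
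factors through the cyclic group of order $k$ if $\kappa=-1$, and through
the dihedral group of order $2k$ if $\kappa=1$. The corresponding cover of
$\calD/\Gamma$ is the stated punctured sphere. By lemma~\ref{lem:end}, each
end is a graph as claimed. Invariance of the graph function follows from
(iii), since the stabilizer of an end then fixes its axis pointwise.

(iii) If $\kappa=-1$, the group $\calG$ fixes the axis of $\gamma_0$
pointwise. One endpoint of this axis is the common eigenline of
lemma~\ref{lem:sym}(ii), and its sign is now $\epsilon_*$. Apply
lemma~\ref{lem:end}(iii). If $\kappa=1$, the three mirrors have a common
point $o$. The axis at cusp $1$ is the geodesic fixed by $\gamma_1$, which
is the intersection of two of the mirrors.
\end{proof}

\section{Jacobi fields}\label{sec:jac}

In this section $u$ is a real $\hat\Gamma$-invariant solution
of~\eqref{eq:jacobi} with $u=O(e^{\varepsilon|s|})$ at the cusps. Here
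$\varepsilon>0$ is smaller than $\delta$ and than $1-\theta_*$ at each cusp.
Interior estimates give the same bound for the derivatives of $u$. At cusp
$j$ define
\[
W_j(u)=\lim_{s\to-\infty}\int_0^{2\pi}(u\,d'-d\,u_s)\,dt .
\]
The limit exists, because the $s$-derivative of the integral decays
exponentially.

If $\kappa=-1$, let $J$ be the normal component of translation along the
common axis. It is an invariant Jacobi field, and
$J=\pm2n_jd+O(e^{\delta s})$ at cusp $j$.

\begin{theorem}\label{thm:nondeg}
Suppose that $W_1(u)=0$. If $\kappa=1$, then $u=0$. If $\kappa=-1$, then $u$
is a multiple of $J$.
\end{theorem}

\begin{proof}
If $\kappa=-1$, Green's identity for $u$ and $J$ shows that $W_2(u)=0$ as
well. Since $u$ and $\Psi$ both solve~\eqref{eq:jacobi}, the form
\[
\omega=(u\Psi_w-u_w\Psi)\,dw-(u\Psi_{\bar w}-u_{\bar w}\Psi)\,d\bar w
\]
is closed. It is holomorphic in $\lambda\in\bbC^*$ and skew-hermitian on
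$\bbS^1$, and $\gamma^*\omega=\Ad U_\gamma\,\omega$.

\emph{Step 1: an equivariant primitive.}
Let $Y_0$ be the primitive of $\omega$ which vanishes at vertex $0$. The
constants $\cc_\gamma=\gamma^*Y_0-\Ad U_\gamma Y_0$ form a cocycle, and
$\cc_{\gamma_0}=0$.

Fix $\lambda\in\bbS^1$. Let $V_j$ be the image of $1-\Ad U_j$ in
$\mathfrak{sl}_2(\bbC)$. It has dimension two and is the orthogonal
complement of the centralizer of $U_j$. We claim that
$\cc_{\gamma_j}\in V_j$. At a vertex of positive angle this is seen by
evaluating at the vertex. At a cusp, lemma~\ref{lem:end}(i) gives
$\tr(\Lambda_j\Psi)=2d+O(e^{\delta s})$. Since
$\omega(\partial_t)=i(u\Psi_s-u_s\Psi)$,
\[
\tr(\Lambda_j\cc_{\gamma_j})=\int_w^{w+2\pi i}\tr(\Lambda_j\omega)
=2iW_j(u)=0 .
\]

The cocycles with this property form the kernel of a linear map
$V_0\oplus V_1\oplus V_2\to\mathfrak{sl}_2(\bbC)$, given by the relation
$\gamma_0\gamma_1\gamma_2=1$. Its image contains
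$V_0+\Ad U_0\,V_1=V_0+V_1$, which is everything by irreducibility. So the
kernel has dimension three. The coboundaries lie in it and also have
dimension three. Hence there is a unique constant $X(\lambda)$ such that
$Y=Y_0+X$ satisfies $\gamma^*Y=\Ad U_\gamma Y$. By uniqueness, $Y$ is
skew-hermitian and real analytic in $\lambda\in\bbS^1$. At the cusps,
$Y=O(e^{\varepsilon|s|})$.

\emph{Step 2: continuation into the disk.}
The function $y=F^{-1}YF$ satisfies
\begin{equation}\label{eq:y}
\begin{split}
dy+[\alpha,y]=\eta
={}&(-2\lambda^{-1}auE_{12}+2buE_{21}-u_w\sigma)\,dw\\
&+(2\lambda auE_{21}-2\bar buE_{12}+u_{\bar w}\sigma)\,d\bar w .
\end{split}
\end{equation}
Put $Z=\adj(B)\,yB$, where $\adj B=(\det B)B^{-1}$. Then
\begin{equation}\label{eq:Z}
dZ+[\xi,Z]=\adj(B)\,\eta B,\qquad \gamma^*Z=S_\gamma^{-1}ZS_\gamma .
\end{equation}
The $d\bar w$ part of the right side of the first equation is holomorphic
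in the disk. The $dw$ part is too, except for a simple pole at $0$ in its
upper right entry.

It follows that the Fourier coefficients of $Z$ of negative index in
$\lambda$ are holomorphic in $w$. By the second equation,
$Z_{12}\,\partial_w$ is a $\Gamma$-invariant vector field. At a cusp,
\eqref{eq:B} gives $Z=O(e^{(\theta_*+\varepsilon)|s|})$, with
$\theta_*+\varepsilon<1$. So the negative coefficients of $Z_{12}$ are
bounded there. They therefore descend to holomorphic vector fields on the
sphere which vanish at three points, and so they are zero.

Thus $Z_{12}$ extends holomorphically to the disk. We have
\[
[\xi,Z]_{12}=-2\lambda^{-1}Z_{11}\,dw,\qquad
[\xi,Z]_{11}=(\lambda^{-1}Z_{21}-\lambda pZ_{12})\,dw .
\]
So the $(1,2)$ entry of~\eqref{eq:Z} shows that $Z_{11}$ extends, and then
the $(1,1)$ entry shows that $Z_{21}$ extends. Hence $y$ is holomorphic in
the disk, except possibly for a pole at $\lambda_0$ when $\kappa=-1$.

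\emph{Step 3: recovering $u$.}
The residue at $\lambda=0$ of the $(1,2)$ entry of~\eqref{eq:y} gives
$y_{11}|_{\lambda=0}=u$. On $\bbS^1$ the entry $y_{11}$ is imaginary, and so
is its mean value. If $\kappa=1$, the mean value is $u$, so $u=0$.

Let $\kappa=-1$. By step 2, $X=Y-Y_0$ is meromorphic near $\lambda_0$. It
commutes with $U_0$, and $(1-\Ad U_2)X=-\cc_{\gamma_2}$ is holomorphic. In
the basis of lemma~\ref{lem:sym}(i), $X$ is diagonal and $(U_2)_{12}$ has a
simple zero. So $X$ has at most a simple pole. Its residue $X_*$ commutes
with $U_0(\lambda_0)$. The residue theorem applied to
$y_{11}\,d\lambda/\lambda$ now gives
\[
u=-\lambda_0^{-1}\re\bigl(F(\lambda_0)^{-1}X_*F(\lambda_0)\bigr)_{11}.
\]
This is a constant multiple of the normal component of the Killing field
$X_*f+fX_*^\dagger$. That field is the sum of a translation along the
common axis and a rotation about it. The normal component of the rotation
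is odd under the reflections, while $u$ and $J$ are even. So $u$ is a
multiple of $J$.
\end{proof}

\section{Constructing closed surfaces}\label{sec:closed}

Three steps remain.

1. Cut each end of the half surface at a distant turning point.

2. Correct the result to a CMC surface which meets a plane orthogonally
along each boundary curve (lemma~\ref{lem:solve}).

3. Choose $\tau$ so that these planes coincide, and reflect.

\subsection{Truncation}

Fix a compact interval $I$ of small positive values of $\tau$, and a
positive integer $m_j$ for each cusp. On each end we now use the
coordinates $(s,t)$ of the Delaunay surface over which it is a graph. They
differ from the earlier ones by $O(e^{\delta s})$. Invariant functions have
period $2\pi$ in $t$. We extend $s$ to a bounded invariant function on the
rest of $\Sigma$.

Let $x$ be arclength along the axis, increasing towards the end. If
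$\kappa=-1$ we use the same $x$ for both cusps. If $\kappa=1$, then $x$ is
real valued and $x=0$ at $o$. The symmetry planes of the Delaunay surface
at cusp $j$ lie at $x_j(\tau)+iT(\tau_j)$, $i\in\bbZ$. The function $x_j$
can be chosen continuous, because the ends converge uniformly for
$\tau\in I$.

For a large integer $N$, let $s_j$ be the turning point with $i=m_jN$. Then
$|s_j|$ is comparable to $N$. Let $\Sigma_N$ be $\Sigma$ with the parts
$s<s_j$ of the ends removed. Multiply the graph function by a cutoff which
is $0$ for $s\le s_j+2$ and $1$ for $s\ge s_j+3$.

Call cusp $2$ the \emph{last} cusp if $\kappa=-1$, and cusp $1$ if
$\kappa=1$. On the ends over the last cusp, let $\chi(s)$ be a cutoff equal
to $1$ near $s_j$ and to $0$ for $s\ge s_j+1$. For small $h\in\bbR$,
translate each point of these ends along the axis by $h\chi(s)$. This gives
an equivariant immersion $f^h$ of $\Sigma_N$. Near each boundary circle it
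is a Delaunay surface meeting a symmetry plane orthogonally.

Let $\mathcal E$ be the space of pairs $(u,h)$, where $h\in\bbR$ and
$u\in C^{2,1/2}(\Sigma_N)$ is $\calG$-invariant with
\[
u_s=0\ \text{on }\partial\Sigma_N,\qquad \int_0^{2\pi}u(s_1,t)\,dt=0 .
\]
H\"older norms are suprema over balls of a fixed size. Let $\calH(u,h)$ be
the mean curvature of the normal graph of $u$ over $f^h$, minus $H$. It is
an invariant function of class $C^{0,1/2}$. The local geometry is bounded
independently of $N$ and $\tau\in I$. So near $0$ the second derivative of
$\calH$ is uniformly bounded, and
\begin{equation}\label{eq:error}
\|\calH(0,0)\|\le e^{-c_0N}
\end{equation}
for some $c_0>0$ and all large $N$. By lemma~\ref{lem:del}(i),
\[
D\calH_0(u,h)=\tfrac12\calJ v,\qquad v=u\pm2n_jh\chi d ,
\]
where $j$ is the last cusp and $\calJ$ is the Jacobi operator of the
truncated surface at $h=0$.

\subsection{Correcting the mean curvature}

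\begin{lemma}\label{lem:linear}
For every $c_1>0$ and all large $N$, the operator $D\calH_0$ is invertible
for all $\tau\in I$, and its inverse has norm at most $e^{c_1N}$.
\end{lemma}

\begin{proof}
The Neumann problem for $\calJ$ on invariant functions has index zero. We
have added one unknown and one constraint, so it suffices to prove an a
priori estimate.

On $[s_j,s_j+1]$ the mean of $v$ over $t$ solves an ordinary differential
equation. So its derivative at $s_j$ is bounded by the local suprema of $v$
and $\calJ v$. At the last cusp this derivative is $\pm2n_jhd'(s_j)$, and
$d'(s_j)$ is bounded away from $0$. This bounds $h$. Schauder estimates then
bound the local $C^{2,1/2}$ norms of $u$ and $v$, up to the boundary, by the
local supremum of $v$ and by $\|\calJ v\|$. As $|s_j|=O(N)$, it is enough to
prove, for each small $\varepsilon>0$, that
\[
\sup e^{\varepsilon s}|v|\le\text{const}\cdot N^2\|\calJ v\| .
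\]

If this fails, there are sequences $N_i\to\infty$, $\tau^{(i)}\to\tau$ and
$v_i$ with $\sup e^{\varepsilon s}|v_i|=1$ and $N_i^2\|\calJ v_i\|\to0$. Let
the supremum be attained at a point with $s=\sigma_i$. We pass to
subsequences as needed.

\emph{Case 1: $\sigma_i\to-\infty$.}
The functions $e^{\varepsilon\sigma_i}v_i(s+\sigma_i,t)$ converge to a
nonzero Jacobi field $v$ of a Delaunay surface, with
$|v|\le e^{-\varepsilon s}$. It is defined on a whole cylinder, or on a half
cylinder $s\ge s_0$, where $s_0$ is a turning point and $v_s(s_0,t)$ is
independent of $t$. The mean of $v$ over $t$ tends to $0$ as
$s\to+\infty$, so it vanishes by lemma~\ref{lem:modes}(ii). In the half
cylinder case $v$ now satisfies the Neumann condition and extends by
reflection. By lemma~\ref{lem:modes}(i), $v=0$, a contradiction.

\emph{Case 2: $\sigma_i$ is bounded.}
The $v_i$ converge to a nonzero invariant Jacobi field $v$ on $\Sigma$ with
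$v=O(e^{\varepsilon|s|})$. At cusp $1$, let $z$ solve $z''+Vz=0$ and put
\[
W^{(i)}(s)=\int_0^{2\pi}(v_iz'-z\,\partial_sv_i)\,dt .
\]
The coefficients of $\calJ$ differ from those of the Delaunay surface by
$O(e^{\delta s})$, and $z$ grows at most linearly. So
\[
|\partial_sW^{(i)}|\le\text{const}\cdot(1+|s|)
\bigl(e^{(\delta-\varepsilon)s}+\|\calJ v_i\|\bigr).
\]
If $W^{(i)}(s_1)=0$ for all $i$, integration from $s_1$ shows that the
corresponding integral for $v$ tends to $0$ as $s\to-\infty$.

For $z=d$ we do have $W^{(i)}(s_1)=0$, since $d(s_1)=0$ and $v_i$ has mean
zero at $s_1$. So $W_1(v)=0$. If $\kappa=1$, theorem~\ref{thm:nondeg} gives
$v=0$. If $\kappa=-1$, it shows that $v$ is a multiple of $J$. But in that
case $\partial_sv_i=0$ at $s_1$ too, so $W^{(i)}(s_1)=0$ for every $z$.
Taking $z$ linearly independent of $d$ shows that the multiple is zero. This
is again a contradiction.
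\end{proof}

\begin{lemma}\label{lem:solve}
For all large $N$ and all $\tau\in I$ there is a solution
$(u,h)\in\mathcal E$ of $\calH(u,h)=0$ with norm at most $e^{-c_0N/2}$. The
number $h$ depends continuously on $\tau$.
\end{lemma}

\begin{proof}
Apply lemma~\ref{lem:linear} with $c_1=c_0/4$. By~\eqref{eq:error} and the
bound on the second derivative, the map
$\mathrm{id}-(D\calH_0)^{-1}\calH$ is a contraction of the ball of radius
$e^{-c_0N/2}$. For fixed $N$, identify the surfaces $\Sigma_N$ for different
$\tau$ by stretching the ends. The contraction is then continuous in $\tau$,
and so is its fixed point.
\end{proof}

By the Neumann condition, the resulting CMC surface meets a plane
orthogonally along each boundary curve. At cusp $j$ this plane is
orthogonal to the axis at the position
\[
X_j(\tau)=x_j(\tau)+m_jN\,T(\tau_j),
\]
with $h(\tau)$ added at the last cusp.

\subsection{Main theorem}

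\begin{theorem}\label{thm:main}
Let $g\ge2$. For every $H>1$ in $\bbH^3$, and for every $H>0$ in $\bbS^3$,
there is a sequence of simple closed CMC surfaces of genus $g$ and mean
curvature $H$ whose areas tend to infinity.
\end{theorem}

\begin{proof}
\emph{Step 1: one mirror in $\bbH^3$.}
Take $k=g$. By lemma~\ref{lem:del}(ii), the ratio $T(\tau)/T(-k\tau)$
exceeds $1$ for small $\tau>0$ and tends to $1$ as $\tau\to0$. Choose $I$ so
that it takes different values at the two endpoints, and choose $m_1/m_2$
strictly between these values. Then
\[
X_1-X_2=N\bigl(m_1T(-k\tau)-m_2T(\tau)\bigr)+O(1)
\]
has opposite signs at the endpoints of $I$ for large $N$. It is continuous,
so it vanishes for some $\tau$. The two planes then coincide. This plane is
$\calG$-invariant, so it contains all $k+1$ boundary curves.

\emph{Step 2: one mirror in $\bbS^3$.}
Take $k=g+1$ and $m_1=1$. Choose $I$ so that $T$ takes different values at
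its endpoints. For large $N$, the function $X_1$ varies by more than $\pi$
on $I$. So $X_1\in\frac\pi2+\pi\bbZ$ for some $\tau$. The plane is then the
great sphere polar to $o$. It is $\calG$-invariant, so it contains all $k$
boundary curves.

\emph{Step 3: reflection.}
Reflection in this plane extends the surface to a $C^2$ immersion of the
double $\hat\Sigma$ of $\Sigma_N$, with mean curvature $H$. By elliptic
regularity it is real analytic. In both cases $\Sigma_N$ is a sphere with
$g+1$ holes, so $\hat\Sigma$ has genus $g$. The area grows linearly in $N$.

\emph{Step 4: simplicity.}
Identify points of $\hat\Sigma$ at which the immersion has the same image
germ. By analyticity this defines a covering, of degree $q$ say. It
preserves orientation because $H\ne0$. So $q$ divides $g-1$, and in
particular $q<k$.

Let $P\in\Sigma_N$ be the point given by vertex $0$. The rotation
$\gamma_0$, of order $k$, descends to the quotient and permutes the fiber
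through $P$. It acts freely away from its fixed points. We show that $P$ is
the only fixed point in this fiber.

In $\bbH^3$ the only other fixed point is the mirror image of $P$. Its image
differs from that of $P$, which is far from the mirror. In $\bbS^3$ there
are three others. At $\gamma_1P$ and at the mirror image of $P$, the angle
of rotation is opposite to that at $P$, and it differs from it since
$k\ge3$. The mirror image of $\gamma_1P$ is mapped to the antipode of the
image of $P$. Hence $q\equiv1\pmod k$, and so $q=1$.
\end{proof}

\begin{corollary}
Let $g\ge2$ and let $\kappa,H$ be real. The simply connected space form of
curvature $\kappa$ contains a closed CMC surface of genus $g$ and mean
curvature $H$ if and only if $H^2+\kappa>0$.
\end{corollary}

\begin{proof}
Necessity was noted in the introduction. For sufficiency, scale so that
$\kappa\in\{0,\pm1\}$ and orient so that $H\ge0$. The case $\kappa=0$ is due
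to Kapouleas~\cite{K2}, and the case $\kappa=1$, $H=0$ to Lawson~\cite{La}.
All other cases are theorem~\ref{thm:main}.
\end{proof}

\section{Open questions}

1. By Alexandrov's theorem the surfaces in $\bbH^3$ cannot be embedded. Does
$\bbS^3$ contain an embedded closed CMC surface of genus $g$ for every $g$
and every $H$?

2. Nondegeneracy was needed only for invariant functions. Are the closed
surfaces nondegenerate, up to isometries, without the symmetry?

3. Determine how the least area of a closed CMC surface of genus $g$ in
$\bbH^3$ grows as $H\to1$.

\end{document}
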